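\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,mathtools,amsthm,natbib,geometry}

\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Th}[Prop]{Theorem}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem{Def}[Prop]{Definition}
\newtheorem{Ag}[Prop]{Agreement}
\newtheorem{Rm}[Prop]{Remark}
\newtheorem{Ex}[Prop]{Example}

\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\Prb}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Cut Loci, Sharp Anti-Concentration of Gaussian Maxima\\ and Application to Gaussian Perimeter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
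Nazarov's inequality bounds the density of a maximum of $N$ standard Gaussian variables by $\sqrt{2\log N}+2$, whatever their correlations. Independent variables only reach about $e^{-1}\sqrt{2\log N}$. We close this gap and show that $e^{-1}$ is the sharp asymptotic constant. More precisely, no correlation structure makes a large Gaussian maximum less dispersed than the Gumbel law of the independent case. This also yields the sharp constant $\pi^2/6$ in the lower bound for its variance. The proof rests on the sign of a Hessian term that is carried by a cut locus; a similar term is behind finite sample smeariness of Fr\'echet means. In application to the maximal Gaussian perimeter of convex sets in $\RR^n$, we reduce the asymptotic upper bound from $0.59\,n^{1/4}$ to $0.3159\,n^{1/4}$, about one percent above the known lower bound. For polyhedra circumscribed about a centered ball we obtain the exact constant.
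\end{abstract}

\noindent{\it AMS 2020 Subject Classification:} Primary 60G15, 60E15; Secondary 52A40, 60G70

\section{Introduction}\label{scn:intro}

For a centered Gaussian vector $(Z_1,\ldots,Z_N)$ with unit variances, the maximum $M=\max_iZ_i$ may fluctuate much less than each coordinate, see e.g. \cite{C14}. A limit to this effect is set by \emph{Nazarov's inequality}: for arbitrary correlations, $z\in\RR^N$ and $a>0$,
\begin{equation}\label{eq:nazarov}
\Prb\{Z_i\le z_i+a\mbox{ for all }i\}-\Prb\{Z_i\le z_i\mbox{ for all }i\}\le a\big(\sqrt{2\log N}+2\big)\,,
\end{equation}
cf. \cite{KOS08,CCK17b}. It is a basic tool for the central limit theorem and the bootstrap in high dimensions \citep{CCK17a}. In geometric terms, it bounds the \emph{Gaussian perimeter}
\[
\Gamma(K):=\int_{\partial K}(2\pi)^{-n/2}e^{-|x|^2/2}\,d\cH^{n-1}(x)
\]
of a closed convex set $K\subset\RR^n$ with nonempty interior. Let $\Gamma^{(N)}$ be the supremum of $\Gamma(K)$ over intersections of at most $N$ half-spaces in any dimension, and let $\Gamma_n$ be the supremum over all such convex sets in $\RR^n$. For the following three problems the order of magnitude is known, but to our knowledge the constant is not.
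\begin{itemize}
\item[(A)] $\Gamma^{(N)}\le\sqrt{2\log N}+2$, which gives \eqref{eq:nazarov}. Independent coordinates give a value smaller by the factor $e$, cf. \cite{CCK15}.
\item[(B)] $(\EE M)^2\var M$ stays bounded away from zero as $\EE M\to\infty$, by \cite{DEZ15}. Independent coordinates give the limit $\pi^2/6$.
\item[(C)] $\Gamma_n\le4n^{1/4}$ by \cite{B93}. \cite{N03} placed $n^{-1/4}\Gamma_n$ asymptotically between $e^{-5/4}$ and $0.64$, the lower bound coming from random polytopes. These constants have been improved to $0.59$ by \cite{R19} and to $0.3125$ by \cite{IX26}.
\end{itemize}
In all three cases the question is whether dependence can produce a sharper concentration than independence does.

Here we settle (A) and (B), where the answer is no. We settle (C) for polyhedra circumscribed about a centered ball, and for general convex sets we leave a gap of about one percent, see Table \ref{tab:constants}. All of these results follow from one inequality. If the facets of a polyhedron $K$ have large and comparable distances $c_i$ from the origin, and Gaussian areas $S_i$, then
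\begin{equation}\label{eq:intro}
\sum_i\frac{S_i}{c_i}\le\gamma(K)\log\frac1{\gamma(K)}+o(1)\,,
\end{equation}
where $\gamma$ is the standard Gaussian measure. The error is uniform in the dimension and in the number of facets. The earlier arguments amount to having $1-\gamma(K)$ on the right-hand side.

\begin{table}[h]
\centering
\begin{tabular}{l||c|c|c}
asymptotic value of & known lower & known upper & this work\\ \hline
$\Gamma^{(N)}/\sqrt{2\log N}$ & $e^{-1}$ & $1$ & $=e^{-1}$\\
smallest $(\EE M)^2\var M$ & $>0$ & $\pi^2/6$ & $=\pi^2/6$\\
$n^{-1/4}\Gamma_n$, circumscribed polyhedra & $0.3125$ & $0.59$ & $=\Gamma_*\approx0.3126$\\
$n^{-1/4}\Gamma_n$, all convex sets & $0.3125$ & $0.59$ & $\le\frac12(2\pi)^{-1/4}<0.3159$
\end{tabular}
\caption{\it Constants in problems (A)--(C). The number $\Gamma_*$ is defined in \eqref{eq:gammastar}.}\label{tab:constants}
\end{table}

Our argument has an analogue in statistics on the circle. There, the Fr\'echet function is a minimum of smooth branches, and differentiating branch by branch misses a part of the Hessian which is located on the cut locus \citep{HH15}. \cite{HEH20} showed that this hidden part acts in one direction only. The Fr\'echet sample mean is always at least as far from the population mean as its Euclidean counterpart, so its \emph{variance modulation}, the variance relative to the Euclidean benchmark, is at least one. We work with maxima of affine functions, whose entire Hessian is located on the cut locus. We couple two copies of such a maximum so that the mixed part of this term has a fixed sign. From this sign we obtain a one-sided comparison with a flat benchmark, here a half-space, and finally that the variance of $M$ relative to the independent case is asymptotically at least one.

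The intermediate step is that gradients of the maximum at two nearby Gaussian points are almost never negatively correlated. This resembles the positivity principle of \cite{T03} for spin glasses, see also \cite{P07}, and coupling two copies through their overlap is a standard device of that theory. The usual proofs of that principle first perturb the Gaussian field. A perturbation would destroy the constants we are after, and our argument needs none. We also use the entropy formula of \cite{F85}, cf. \cite{L13}, Hessian martingales as in \cite{E15}, and the prisms and radial projection of \cite{N03}. Recent related work concerns the size of Gaussian maxima rather than their spread: \cite{M26} proved the weak simplex conjecture by a stochastic domination, and \cite{HK25} showed that random antipodal caps are optimal partial coverings in a subexponential regime.

In Section \ref{scn:cut} we introduce the cut locus term and derive the positivity principle. Section \ref{scn:entropy} proves \eqref{eq:intro}. It is applied to (A) and (B) in Section \ref{scn:maxima} and to (C) in Section \ref{scn:convex}. Section \ref{scn:outlook} lists what remains open. The longer estimates are collected in the appendix.

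\section{The Cut Locus Term}\label{scn:cut}

We write $\gamma$ both for the standard Gaussian measure on $\RR^n$ and for its density, $\varphi$ and $\Phi$ for the standard normal density and distribution function, and $a_\pm=\max\{\pm a,0\}$.

\begin{Ag}\label{ag:psi}
Throughout, $u_1,\ldots,u_N\in\RR^n$ are distinct unit vectors, $c_1,\ldots,c_N\in\RR$, and
\[
\psi_i(x)=\ip x{u_i}-c_i,\qquad\psi=\max_i\psi_i,\qquad V_i=\{\psi=\psi_i\}\,.
\]
The gradient $\nu=\nabla\psi$ exists almost everywhere and equals $u_i$ in the interior of $V_i$. Every intersection of finitely many half-spaces has the form $\{\psi\le0\}$.
\end{Ag}

\subsection{Definition and Sign of the Cut Locus Term}

\begin{Def}[Cut locus term]
Let $f=\max_\alpha f_\alpha$ be a maximum of finitely many affine functions on $\RR^d$ with distinct gradients $a_\alpha$. Its \emph{cut locus} is the union of the sets $C_{\alpha\beta}=\{f=f_\alpha=f_\beta\}$, $\alpha\ne\beta$. Its \emph{cut locus term} is the matrix valued measure
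\begin{equation}\label{eq:hessian}
\sum_{\{\alpha,\beta\}}\frac{(a_\alpha-a_\beta)(a_\alpha-a_\beta)^T}{|a_\alpha-a_\beta|}\,\cH^{d-1}\big|_{C_{\alpha\beta}}\,,
\end{equation}
where the sum is over pairs of distinct indices whose cells $\{f=f_\alpha\}$ have nonempty interior.
\end{Def}

The gradient of $f$ is constant on each cell. By the divergence theorem, \eqref{eq:hessian} is therefore the distributional Hessian of $f$.

\begin{Ex}[The circle]
Let $F_m$ be the Fr\'echet function of $m$ points on the circle $[-\pi,\pi)$. Then $x^2-F_m(x)$ is a maximum of affine functions, and its cut locus term puts mass $4\pi/m$ at the antipode of each point. Averaging over a sample with continuous density $p$ gives the second derivative $2(1-2\pi p(\overline\mu))$ of the population Fr\'echet function at $\mu$, with $\overline\mu$ the antipode of $\mu$. This is the factor responsible for Type I finite sample smeariness in \cite{HEH20}.
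\end{Ex}

Let $(B_r)_{0\le r\le1}$ be a standard Brownian motion in $\RR^n$. For $0<t\le1$ put
\[
X=B_1,\qquad Y_t=B_{1-t},\qquad X=Y_t+\sqrt t\,G,\qquad X'=Y_t+\sqrt t\,G'\,,
\]
where the third equation defines $G$, and $G'\sim\gamma$ is independent of the Brownian motion. We call $X'$ a \emph{$t$-replica} of $X$. Both have law $\gamma$, their correlation is $1-t$, and
\begin{equation}\label{eq:bridge}
Y_t=(1-t)X+\sqrt{t(1-t)}\,G^*\quad\mbox{with $G^*\sim\gamma$ independent of $X$.}
\end{equation}
Their \emph{overlap} is $Q_t=\ip{\nu(X)}{\nu(X')}$. For $\kappa>0$ we couple two copies of $\psi$ by rewarding negative overlaps:
\[
\Psi_\kappa(x,x')=\max_{i,j}\big\{\psi_i(x)+\psi_j(x')-\kappa\ip{u_i}{u_j}\big\},\qquad r_\kappa(t)=\EE\Psi_\kappa(X,X')-2\,\EE\psi(X)\,.
\]

\begin{Prop}[Sign of the cut locus term]\label{prop:sign}
The measure $\sum_{k=1}^n\partial_{x_k}\partial_{x'_k}\Psi_\kappa$ is nonpositive. In consequence, $r_\kappa$ is nondecreasing on $(0,1]$.
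\end{Prop}

\begin{proof}
By \eqref{eq:hessian}, on the interface between the branches $(i,j)$ and $(k,l)$ the measure has a density which is a positive multiple of $\ip{u_i-u_k}{u_j-u_l}$. At a point of this interface both branches are maximal, so their sum is at least the sum of the branches $(i,l)$ and $(k,j)$. In this comparison the terms $\psi_i,\psi_j,\psi_k,\psi_l$ cancel, which leaves $-\kappa\ip{u_i-u_k}{u_j-u_l}\ge0$.

For $0\le\rho<1$, the density $p_\rho$ of two standard Gaussian vectors with correlation $\rho$ satisfies $\partial_\rho p_\rho=\sum_k\partial_{x_k}\partial_{x_k'}p_\rho$, cf. \cite{P54}. As $\Psi_\kappa$ is Lipschitz, integration by parts gives $\partial_\rho\int\Psi_\kappa p_\rho\le0$. Now put $\rho=1-t$.
\end{proof}

\subsection{Positivity of Overlaps}

\begin{Th}[Positivity principle]\label{thm:positive}
For all $T,\eps>0$ there is $b_0$, depending only on $T$ and $\eps$, with the following property. If $b\ge b_0$ and $\EE\ip X{\nu(X)}\le b$, then
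\[
\EE(Q_t)_-\le\eps\qquad\mbox{for all }0<t\le T/b^2\,.
\]
\end{Th}

\begin{proof}
Let $e_t=\EE[\nu(X)\mid Y_t]$ and
\[
g(t)=\EE|e_t|^2=\EE Q_t,\qquad\omega(t)=\big(\EE(Q_t-|e_t|^2)^2\big)^{1/2}\,.
\]
The function $g$ is nonincreasing with values in $[0,1]$. For $t\le s\le s'\le1$ and $\kappa=\sqrt{s'}$, Lemma \ref{lem:lower}, Proposition \ref{prop:sign} and Lemma \ref{lem:upper} give, in this order,
\[
\kappa\big(\EE(Q_t)_--g(s)-\omega(s)\big)-bs\le r_\kappa(t)\le r_\kappa(s')\le\kappa\big(e^3\omega(s')-g(s')\big)\,.
\]
Bounding $\omega(s)$ and $\omega(s')$ by Lemma \ref{lem:symmetric}, we obtain with an absolute constant $C$
\begin{equation}\label{eq:twoscales}
\EE(Q_t)_-\le C\big(g(s/2)-g(s')\big)^{1/4}+\frac{bs}{\sqrt{s'}}\,.
\end{equation}
Fix an integer $m\ge1$, let $T_0=\max\{T,m\}$ and $T_{k+1}=2T_k^4$, and suppose that $b^2\ge T_m$. The intervals $[T_k/(2b^2),T_k^4/b^2]$, $0\le k<m$, lie in $(0,1]$ and have disjoint interiors. On one of them $g$ decreases by at most $1/m$. For this $k$, take $s=T_k/b^2$ and $s'=T_k^4/b^2$. Then the right-hand side of \eqref{eq:twoscales} is at most $Cm^{-1/4}+1/m$, which is below $\eps$ for large $m$.
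\end{proof}

\section{An Entropy Bound for Gaussian Perimeters}\label{scn:entropy}

Suppose that $K=\{\psi\le0\}$ has nonempty interior. For $\ell\ge0$ let
\[
K_\ell=\{\psi\le\ell\},\qquad S_i(\ell)=\int_{V_i\cap\{\psi=\ell\}}\gamma\,d\cH^{n-1},\qquad S_i=S_i(0)\,.
\]
Thus $\Gamma(K_\ell)=\sum_iS_i(\ell)$, and $\gamma(K_\ell)-\gamma(K)=\int_0^\ell\Gamma(K_r)\,dr$ by the coarea formula. Omitting some of the half-spaces can only enlarge the remaining $S_i$. We first recall the prism argument of \cite{N03}.

\begin{Lem}\label{lem:prism}
For $\ell\ge0$ the following hold.
\begin{itemize}
\item[(i)] If $x\in V_i$, then $x+\ell u_i\in V_i$ and $\psi(x+\ell u_i)=\psi(x)+\ell$.
\item[(ii)] $S_i(\ell)\ge e^{-c_i\ell-\ell^2/2}S_i$.
\item[(iii)] $\sum_iS_i/(1+(c_i)_+)\le1-\gamma(K)$.
\end{itemize}
\end{Lem}

\begin{proof}
Assertion (i) follows from $\ip{u_i}{u_j}\le1$, and (ii) follows by translating the $i$-th facet by $\ell u_i$. For (iii), integrate (ii) over $\ell>0$, sum over $i$, and use the Mills ratio bound $(1-\Phi(c))/\varphi(c)\ge1/(1+c_+)$.
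\end{proof}

Let $\cE(v)=v\log(1/v)$ on $[0,1]$. This function is continuous and concave, with maximum $e^{-1}$.

\begin{Th}[Entropy bound]\label{thm:main}
For every $L\ge1$ there is a nonincreasing function $\eps_L$ on $[1,\infty)$ with $\lim_{c\to\infty}\eps_L(c)=0$ such that, for all $n$ and $N$,
\[
\sum_{i=1}^N\frac{S_i}{c_i}\le\cE\big(\gamma(K)\big)+\eps_L(c)\qquad\mbox{whenever $c\le c_i\le Lc$ for all $i$.}
\]
\end{Th}

\begin{proof}
By Lemma \ref{lem:prism}(iii), the left-hand side is at most $2$. Consider any sequence of such polyhedra with $c\to\infty$. It suffices to show that $\sum_iS_i/c_i\le\cE(\gamma(K))+o(1)$ along a subsequence.

\textit{Step 1. Reduction.} Lemma \ref{lem:prism}(ii) gives $\sum_iS_i/c_i\le e^{L+1}\gamma(K_{1/c})$. We may therefore assume that $\gamma(K_{1/c})$ is bounded away from zero. Since $\psi$ is $1$-Lipschitz, $\var\psi(X)\le1$, and Chebyshev's inequality shows that $\EE\psi(X)$ is bounded above. On $V_i$ we have $h:=\ip X{\nu(X)}=c_i+\psi(X)$. Hence, for large $c$,
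\begin{equation}\label{eq:b}
\EE\ip X{\nu(X)}\le2Lc\,.
\end{equation}

\textit{Step 2. Entropy as a boundary integral.} Let $f=f_{t,\ell}$ be given by $f(y)=\Prb\{y+\sqrt t\,G'\in K_\ell\}$. It\^o's formula for $f\log f$ along the Brownian motion yields the standard identity
\begin{equation}\label{eq:entropy}
\cE\big(\gamma(K_\ell)\big)=\frac12\int_0^1\EE\,\frac{|\nabla f_{t,\ell}|^2}{f_{t,\ell}}(Y_t)\,dt\,.
\end{equation}
With $p_t$ the density of $\sqrt t\,G'$, we have two expressions for the gradient,
\[
\nabla f(y)=-\int_{\partial K_\ell}\nu(x)\,p_t(x-y)\,d\cH^{n-1}(x),\qquad
\nabla\log f(y)=t^{-1/2}\,\EE\big[G'\mid y+\sqrt t\,G'\in K_\ell\big]\,.
\]
Fix $\theta\in(0,1]$ and define
\[
A=\{0\le\psi(X)\le\theta/c\},\qquad D=\ip G{\nu(X)},\qquad
W_t=-\EE\big[\ip{G'}{\nu(X)}\;\big|\;X,\,Y_t,\,\psi(X')\le\psi(X)\big]\,.
\]
By \eqref{eq:bridge}, the conditional law of $D$ given $X$ is $\cN(\sqrt t\,h,1-t)$. By convexity, $\psi(X')\le\psi(X)$ implies $\ip{G'}{\nu(X)}\le D$, so that $W_t\ge-D$. This justifies Fubini's theorem in the following computation. Multiply the two expressions for the gradient, average over $Y_t$, and integrate over $\ell$ with the coarea formula to obtain
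\[
\int_0^{\theta/c}\EE\,\frac{|\nabla f_{t,\ell}|^2}{f_{t,\ell}}(Y_t)\,d\ell=t^{-1/2}\,\EE[\one_AW_t]\,.
\]
In particular, the right-hand side is nonnegative. We insert this into \eqref{eq:entropy} and substitute $t=T/c^2$. For every fixed $T_0$ and large $c$,
\begin{equation}\label{eq:boundary}
c\int_0^{\theta/c}\cE\big(\gamma(K_\ell)\big)\,d\ell\ge\frac12\int_0^{T_0}\EE[\one_AW_{T/c^2}]\,\frac{dT}{\sqrt T}\,.
\end{equation}

\textit{Step 3. Comparison with a half-space.} Let $\varrho=\varphi/\Phi$, which is decreasing and $1$-Lipschitz. If $K$ were a half-space, we would have $W_t=\varrho(D)$. In general, Proposition \ref{prop:half} derives from \eqref{eq:b} and Theorem \ref{thm:positive} that
\[
\EE\big[\one_A(\varrho(D)-W_t)_+\big]\to0\qquad\mbox{for $t=T/c^2$ and every fixed $T>0$.}
\]
These expectations are bounded uniformly in $T\le T_0$, because $\varrho(D)-W_t\le\varrho(D)+D\le1+|D|$. By dominated convergence we may replace $W_t$ by $\varrho(D)$ in \eqref{eq:boundary}, at a cost of $o(1)$. On $A$ we have $\lambda:=h/c\in[1,L+1]$, and given $X$ the law of $D$ is $\cN(\lambda\sqrt T,1-t)$. For standard normal $Z$,
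\[
\frac12\int_0^{T_0}\EE\varrho(\lambda\sqrt T+Z)\,\frac{dT}{\sqrt T}\ge\frac1\lambda\int_0^{\sqrt{T_0}}\EE\varrho(v+Z)\,dv,
\qquad\int_0^\infty\EE\varrho(v+Z)\,dv=-\EE\log\Phi(Z)=1\,.
\]
Since $T_0$ is arbitrary, we conclude with Lemma \ref{lem:prism}(ii) that
\[
c\int_0^{\theta/c}\cE\big(\gamma(K_\ell)\big)\,d\ell\ge\EE\Big[\one_A\frac ch\Big]-o(1)
=c\int_0^{\theta/c}\sum_i\frac{S_i(\ell)}{c_i+\ell}\,d\ell-o(1)\ge\theta e^{-L\theta}\sum_i\frac{S_i}{c_i}-o(1)\,.
\]

\textit{Step 4. Removing the average.} For $\ell\le\theta/c$, Lemma \ref{lem:prism}(iii) applied to $K_\ell$ gives $\Gamma(K_\ell)\le Lc+2$. Hence $0\le\gamma(K_\ell)-\gamma(K)\le2L\theta$ for large $c$. Divide the last display by $\theta$, let $c\to\infty$, and then let $\theta\to0$. The assertion follows from the uniform continuity of $\cE$.
\end{proof}

\begin{Ex}[Independent coordinates]\label{ex:iid}
Let the $u_i$ be orthonormal and all $c_i=c$, with $N(1-\Phi(c))\to\tau\in(0,\infty)$ as $N\to\infty$. Then $\gamma(K)\to e^{-\tau}$ and $\sum_iS_i/c=N\varphi(c)\Phi(c)^{N-1}/c\to\tau e^{-\tau}$. So Theorem \ref{thm:main} is sharp for every value of $\gamma(K)$.
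\end{Ex}

\section{Anti-Concentration of Gaussian Maxima}\label{scn:maxima}

We first determine the constant in problem (A).

\begin{Th}[Sharp form of Nazarov's inequality]\label{thm:nazarov}
As $N\to\infty$,
\[
\Gamma^{(N)}=\big(e^{-1}+o(1)\big)\sqrt{2\log N}\,.
\]
Consequently, \eqref{eq:nazarov} holds with $a(e^{-1}+o(1))\sqrt{2\log N}$ on the right-hand side, uniformly in $a$, $z$ and the correlations, and $e^{-1}$ cannot be replaced by a smaller number.
\end{Th}

\begin{proof}
Let $c_*=\sqrt{2\log N}$ and $0<\eps<1$. A facet with $c_i>c_*$ has $S_i\le\varphi(c_*)\le1/N$, so these facets contribute at most $1$ to $\Gamma(K)$. By Lemma \ref{lem:prism}(iii), those with $c_i<\eps c_*$ contribute at most $\eps c_*+1$. Omit both groups of half-spaces and apply Theorem \ref{thm:main} with $L=1/\eps$. The remaining facets contribute at most $c_*(e^{-1}+\eps_L(\eps c_*))$. Letting $N\to\infty$ and then $\eps\to0$ proves the upper bound.

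Writing $Z_i=\ip X{u_i}$ and $c_i=z_i$, the left-hand side of \eqref{eq:nazarov} is $\gamma(K_a)-\gamma(K)$. By the coarea formula this is at most $a\Gamma^{(N)}$. Example \ref{ex:iid} with $\tau=1$ has $c\sim c_*$ and shows that both bounds are sharp.
\end{proof}

The next result gives the whole profile, and it does not involve $N$. Let $F$ be the distribution function of $M=\max_iZ_i$, and let $\Lambda(x)=\exp(-e^{-x})$ be the Gumbel distribution function.

\begin{Th}[The Gumbel law is least dispersed]\label{thm:gumbel}
For every centered Gaussian vector with unit variances and almost every $x\ge1$,
\begin{equation}\label{eq:density}
F'(x)\le x\Big(F(x)\log\frac1{F(x)}+\eps_1(x)\Big)\,.
\end{equation}
Along any sequence of such vectors with $\EE M\to\infty$, the following hold.
\begin{itemize}
\item[(i)] $\liminf\,\EE M\cdot\big(F^{-1}(w)-F^{-1}(v)\big)\ge\Lambda^{-1}(w)-\Lambda^{-1}(v)$ for all $0<v<w<1$.
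\item[(ii)] $\liminf\,(\EE M)^2\var M\ge\pi^2/6$.
\end{itemize}
For independent coordinates, (i) and (ii) are equalities.
\end{Th}

\begin{proof}
Inequality \eqref{eq:density} is Theorem \ref{thm:main} with all $c_i=x$, since then $F'(x)=\sum_iS_i$. As $\var M\le1$, both quantiles in (i) are $\EE M+O(1)$. Between them $\cE(F)$ is bounded away from zero, and \eqref{eq:density} gives
\[
(\Lambda^{-1}\circ F)'=F'/\cE(F)\le(1+o(1))\,\EE M\,.
\]
Integration yields (i). Assertion (ii) follows from Fatou's lemma, the formula
\[
\var M=\iint_{0<v<w<1}\big(F^{-1}(w)-F^{-1}(v)\big)^2\,dv\,dw
\]
and the fact that $\Lambda$ has variance $\pi^2/6$. The independent case is the classical Gumbel limit theorem, with convergence of moments by \cite{P68}.
\end{proof}

\begin{Rm}
In analogy to \cite{HEH20}, one may call $6\pi^{-2}(\EE M)^2\var M$ the variance modulation of $M$. By (ii), it is asymptotically at least one, whatever the signs of the correlations. This settles problem (B).
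\end{Rm}

\section{Maximal Gaussian Perimeter of Convex Sets}\label{scn:convex}

Let $\Gamma_n^\circ\le\Gamma_n$ be the supremum of $\Gamma(K)$ over polyhedra in $\RR^n$ for which all $c_i$ are equal and positive. With standard normal $Z$, define
\begin{equation}\label{eq:gammastar}
\Gamma_*=\sup_{a,\tau>0}\;a\,\EE\Big[\tau e^{sZ}\exp\big(-\tau e^{sZ}\big)\Big],\qquad\mbox{where }s=a^2/\sqrt2\,.
\end{equation}
Numerically, $\Gamma_*\approx0.3126$. This decimal value is not used in the proofs.

\begin{Th}\label{thm:ball}
We have
\begin{itemize}
\item[(i)] $\displaystyle\limsup_{n\to\infty}n^{-1/4}\Gamma_n\le\tfrac12(2\pi)^{-1/4}=0.3158\ldots$,
\item[(ii)] $\displaystyle\lim_{n\to\infty}n^{-1/4}\Gamma_n^\circ=\Gamma_*$. In particular, $\displaystyle\liminf_{n\to\infty}n^{-1/4}\Gamma_n\ge\Gamma_*$.
\end{itemize}
\end{Th}

\begin{proof}
\textit{Step 1. Reduction.} By truncation and approximation it suffices to consider polyhedra, because the measures $\cH^{n-1}|_{\partial K}$ converge weakly under Hausdorff convergence of convex bodies. Fix $0<\eps<1$. By Lemma \ref{lem:prism}(iii), the facets with $c_i<\eps n^{1/4}$ contribute at most $\eps n^{1/4}+1$ to the perimeter. For the intersection $K''$ of the half-spaces with $c_i>n^{1/4}/\eps$, the divergence theorem gives
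\[
\int_{\partial K''}\ip x{\nu(x)}\,\gamma\,d\cH^{n-1}=\EE\big[(n-|X|^2)\one_{K''}(X)\big]\le\sqrt{2n}\,.
\]
So these facets contribute at most $\sqrt2\,\eps n^{1/4}$. We omit both groups. As $\eps$ is arbitrary, for the upper bounds it remains to treat sequences of polyhedra $K^n\subset\RR^n$ with
\begin{equation}\label{eq:range}
\eps\le n^{-1/4}c_i\le1/\eps\qquad\mbox{for all }i\,,
\end{equation}
and we may pass to subsequences. If $\gamma(K^n)\to0$, then $\Gamma(K^n)=o(n^{1/4})$ by Theorem \ref{thm:main}. We thus assume that $\gamma(K^n)$ is bounded away from zero.

\textit{Step 2. Proof of (i).} Let $\xi(x)=(|x|^2-n)/\sqrt{2n}$ and $h(x)=\ip x{\nu(x)}$, so that $h=c_i$ on the $i$-th facet. For $k=0,1,2$, let $\mu^n_k$ be the image under $\xi$ of the measure $n^{-k/4}h^{k-1}\gamma\,d\cH^{n-1}$ on $\partial K^n$. Then $\mu_1^n(\RR)=n^{-1/4}\Gamma(K^n)$. By Proposition \ref{prop:radial}, along a subsequence $\mu_k^n\to\mu_k$ weakly, and for some nonincreasing $U\colon\RR\to[0,1]$,
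\begin{equation}\label{eq:profile}
\mu_0\le\varphi\,\cE(U)\,dz,\qquad\mu_2=\sqrt2\,\varphi\cdot(-dU)\,.
\end{equation}
By \eqref{eq:range}, $\mu_1$ and $\mu_2$ are dominated by multiples of $\mu_0$. Hence each $\mu_k$ has a density $p_k$, and $U$ is locally absolutely continuous. For every $\lambda>0$ we have $2\mu_1^n\le\lambda\mu^n_0+\lambda^{-1}\mu^n_2$ by the inequality of arithmetic and geometric means, and this passes to the limit. Thus $p_1\le\sqrt{p_0p_2}$ almost everywhere. By Cauchy--Schwarz,
\[
\mu_1(\RR)\le2^{1/4}\int\varphi\sqrt{\cE(U)\,|U'|}\,dz\le2^{1/4}\Big(\int\varphi^2\Big)^{1/2}\Big(\int_0^1\cE\Big)^{1/2}=\frac12(2\pi)^{-1/4}\,,
\]
since $\int\varphi^2=1/(2\sqrt\pi)$ and $\int_0^1\cE=1/4$.

\textit{Step 3. Upper bound in (ii).} If all $c_i=c$, we may assume that $n^{-1/4}c\to a$. Then $\mu_2=a\mu_1=a^2\mu_0$, and \eqref{eq:profile} gives $-U'\le s\,\cE(U)$ with $s=a^2/\sqrt2$. So $\log(-\log U)$ is $s$-Lipschitz wherever $0<U<1$. Either $U$ is constant and $\mu_1=0$, or $\tau=-\log U(0)\in(0,\infty)$. In the latter case, $U(z)-\exp(-\tau e^{sz})$ is nonnegative for $z\ge0$ and nonpositive for $z\le0$. As $\varphi'$ has the opposite signs, two integrations by parts yield
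\[
\mu_1(\RR)=\frac{\sqrt2}a\int\varphi'U\,dz\le\frac{\sqrt2}a\int\varphi'(z)\exp(-\tau e^{sz})\,dz=a\,\EE\big[\tau e^{sZ}\exp(-\tau e^{sZ})\big]\le\Gamma_*\,.
\]

\textit{Step 4. Lower bound in (ii).} We evaluate the random construction of \cite{N03}. Let $c=an^{1/4}$ and take $N\sim\tau e^{s^2/2}c/\varphi(c)$ independent normals $u_i$, uniform on the sphere. A point $x$ lies outside of a given random half-space with probability
\[
p(x)\sim\frac{(1-c^2/|x|^2)^{(n-1)/2}}{c\sqrt{2\pi}}\sim\frac{\varphi(c)}c\,e^{s\xi(x)-s^2/2}\,,
\]
uniformly for bounded $\xi(x)$. The expected perimeter is $N\varphi(c)\,\EE(1-p(\widetilde X))^{N-1}$, where $\widetilde X$ is Gaussian on a hyperplane at distance $c$, so that $|\widetilde X|^2-c^2\sim\chi^2_{n-1}$. Since $\xi(\widetilde X)$ converges in law to $Z+s$, the expected perimeter divided by $n^{1/4}$ tends to
\[
a\,\tau e^{s^2/2}\,\EE\exp\big(-\tau e^{s(Z+s)}\big)=a\,\EE\big[\tau e^{sZ}\exp(-\tau e^{sZ})\big]\,.\qedhere
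\]
\end{proof}

\section{Discussion and Outlook}\label{scn:outlook}

The sign of one cut locus term has sufficed to show that independence is asymptotically extremal for the density, the quantile spacings and the variance of a Gaussian maximum.

Problem (C) is not completely solved. For general convex sets we have only confined the constant to the interval from $\Gamma_*$ to $\frac12(2\pi)^{-1/4}$, and we have not shown that $n^{-1/4}\Gamma_n$ converges. Step 2 of the proof of Theorem \ref{thm:ball} allows the distance of the relevant facets to vary freely with the radius $|x|$, which we believe cannot happen without loss. We conjecture that the limit is $\Gamma_*$.

Our results are asymptotic. The choice of scales in Theorem \ref{thm:positive} gives very slow convergence, so the bound in Theorem \ref{thm:nazarov} cannot yet replace \eqref{eq:nazarov} at a given $N$. It would be useful to have a good explicit bound for $\eps_L$, and to know whether the condition $c_i\le Lc$ in Theorem \ref{thm:main} can be dropped.

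\appendix
\section*{Appendix}

\section{Lemmata for the Proof of Theorem \ref{thm:positive}}

We use $e_t$, $g$ and $\omega$ as defined in that proof. The first lemma says that the overlap is nearly determined by $Y_t$ at every scale on which $g$ hardly changes.

\begin{Lem}\label{lem:symmetric}
For $0<t\le1$ we have $\omega(t)\le3\big(g(t/2)-g(t)\big)^{1/4}$.
\end{Lem}

\begin{proof}
Let $H_t$ be the Hessian of $y\mapsto\EE\psi(y+\sqrt t\,G')$, evaluated at $Y_t$. For a unit vector $v$, Gaussian integration by parts gives
\[
\ip v{H_tv}=t^{-1/2}\,\EE\big[\ip{\nu(X)}v\ip Gv\mid Y_t\big]\le t^{-1/2}\,.
\]
Together with convexity, $0\preceq H_t\preceq t^{-1/2}I$. In the time variable $1-t$, both $e_t$ and $H_t$ are martingales. The first has differential $H_t\,dB_{1-t}$ and tends to $\nu(X)$ as $t\to0$. Hence the conditional covariance matrix of $\nu(X)$ given $Y_t$ satisfies
\[
\Sigma_t=\int_0^t\EE[H_r^2\mid Y_t]\,dr\preceq\int_0^tr^{-1/2}\,\EE[H_r\mid Y_t]\,dr=2\sqrt t\,H_t\,.
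\]
Moreover, by It\^o's isometry and Jensen's inequality,
\[
g(t/2)-g(t)=\int_{t/2}^t\EE\tr H_r^2\,dr\ge\frac t2\,\EE\tr H_t^2\,.
\]
Given $Y_t$, the vectors $\nu(X)$ and $\nu(X')$ are i.i.d. with mean $e_t$, and $\tr\Sigma_t=1-|e_t|^2$. The conditional variance of $Q_t$ is therefore
\[
\tr\Sigma_t^2+2\ip{e_t}{\Sigma_te_t}\le2\|\Sigma_t\|_{\rm op}\le4\,(t\tr H_t^2)^{1/2}\,.
\]
Taking expectations yields $\omega(t)^2\le4\sqrt2\,(g(t/2)-g(t))^{1/2}$.
\end{proof}

\begin{Lem}\label{lem:upper}
For $0<t\le1$ and $\kappa=\sqrt t$ we have $r_\kappa(t)\le\kappa\big(e^3\omega(t)-g(t)\big)$.
\end{Lem}

\begin{proof}
Let $(I,J)$ be the almost surely unique maximizer in $\Psi_\kappa(X,X')$ and let $q=\ip{u_I}{u_J}$. Since $\Psi_\kappa(X,X')\le\psi(X)+\psi(X')-\kappa q$, it suffices to show that $\EE\big|q-|e_t|^2\big|\le e^3\omega(t)$.

If $(I,J)=(i,j)$, then maximality in each index separately gives $X-\kappa u_j\in V_i$ and $X'-\kappa u_i\in V_j$. These two events are independent given $Y_t$. As $X-\kappa u_j=Y_t+\sqrt t\,(G-u_j)$, shifting the Gaussian vectors $G$ and $G'$ shows that
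\[
\Prb\{(I,J)=(i,j)\mid Y_t\}\le\EE\big[\one_{V_i}(X)\one_{V_j}(X')\,\mathcal L\mid Y_t\big],\qquad
\mathcal L=e^{-\ip G{\nu(X')}-\ip{G'}{\nu(X)}-1}\,.
\]
Multiply by $\big|\ip{u_i}{u_j}-|e_t|^2\big|$ and sum over $i,j$ to obtain
\[
\EE\big|q-|e_t|^2\big|\le\EE\Big[\big|Q_t-|e_t|^2\big|\,\mathcal L\Big]\le\omega(t)\,(\EE\mathcal L^2)^{1/2}\,.
\]
Finally, $G$ is independent of $X'$ and $G'$ is independent of $X$. By Cauchy--Schwarz, $\EE\mathcal L^2\le e^{-2}\,\EE e^{-4\ip G{\nu(X')}}=e^6$.
\end{proof}

\begin{Lem}\label{lem:lower}
If $\EE\ip X{\nu(X)}\le b$, then for $0<t\le s\le1$ and $\kappa>0$,
\[
r_\kappa(t)\ge\kappa\big(\EE(Q_t)_--g(s)-\omega(s)\big)-bs\,.
\]
\end{Lem}

\begin{proof}
Let $X'$ be a $t$-replica of $X$, and let $X''=Y_s+\sqrt s\,G''$ with a further independent $G''\sim\gamma$. Then $X''$ has correlation $1-s$ with both $X$ and $X'$, and $Q''=\ip{\nu(X)}{\nu(X'')}$ has the law of $Q_s$. Let $X\in V_i$, $X'\in V_j$ and $X''\in V_k$. Testing $\Psi_\kappa$ with the branches $(i,j)$ and $(i,k)$ gives
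\[
\Psi_\kappa(X,X')-\psi(X)-\psi(X')\ge-\kappa\min\{Q_t,Q''\}-\delta,\qquad\delta=\psi(X')-\psi_k(X')\ge0\,.
\]
Here $\delta=\psi(X')-\psi(X'')+\ip{X''-X'}{\nu(X'')}$. Since $\EE[X'\mid X'']=(1-s)X''$, we get $\EE\delta=s\,\EE\ip X{\nu(X)}\le bs$. Furthermore,
\[
\min\{Q_t,Q''\}\le Q''-(Q_t)_-+(Q'')_-\,.
\]
The claim follows from $\EE Q''=g(s)$ and $\EE(Q'')_-\le\EE\big|Q_s-|e_s|^2\big|\le\omega(s)$.
\end{proof}

\section{The Half-Space Comparison for Theorem \ref{thm:main}}

We use $A$, $D$, $W_t$ and $\varrho$ as defined in the proof of Theorem \ref{thm:main}.

\begin{Prop}\label{prop:half}
Consider a sequence of polyhedra with $c\le c_i\le Lc$ and $c\to\infty$ which satisfy \eqref{eq:b}. For fixed $T>0$ and $t=T/c^2$ we have $\EE\big[\one_A(\varrho(D)-W_t)_+\big]\to0$.
\end{Prop}

\begin{proof}
Given $(X,Y_t)$, write $\nu=\nu(X)$ and $Z=\ip{G'}\nu$, and consider the convex set
\[
C=\{g:\psi(Y_t+\sqrt t\,g)\le\psi(X)\}\subset\{g:\ip g\nu\le D\}\,.
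\]
Its measure $\gamma(C)$ is the conditional distribution function of $\psi(X)$ given $Y_t$, evaluated at $\psi(X)$. Hence $\Prb\{\gamma(C)\le\eta\}\le\eta$ for $\eta>0$. Also $\EE[\one_AD^2]$ is bounded along the sequence. For $B>0$ put
\[
C_B=\{g\in C:g-B\nu\in C\},\qquad\beta=\gamma(C\setminus C_B)\,.
\]

\textit{Step 1. We have $\EE[\one_A\beta]\to0$.} With $\widehat X=X'-B\sqrt t\,\nu$, this expectation is the probability of $A\cap\{\psi(X')\le\psi(X)<\psi(\widehat X)\}$. By convexity,
\[
\psi(\widehat X)\le\psi(X')-B\sqrt t\,\ip{\nu(\widehat X)}\nu\,.
\]
So for every $\eps>0$, the event implies one of the two alternatives
\begin{equation}\label{eq:alternatives}
\ip{\nu(\widehat X)}\nu<-\eps\qquad\mbox{or}\qquad0\le\psi(X)-\psi(X')<\eps B\sqrt t\,.
\end{equation}
Given $(X,Y_t)$, the law of $\widehat X$ has density $e^{-BZ-B^2/2}$ with respect to that of $X'$. By Cauchy--Schwarz, the first alternative has probability at most $e^{B^2/2}\,\Prb\{Q_t<-\eps\}^{1/2}$. This tends to zero by Theorem \ref{thm:positive} with $b=2Lc$.

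For the second alternative, condition on $(Y_t,G')$ instead, and let $\delta=\eps B$ and $R>0$. Let $E$ be the set of values of $G$ for which this alternative holds and $D\le R$. For each integer $k$ with $0\le k\delta\le1$, translate the part of $E$ on which $X\in V_i$ by $k\delta u_i$. By Lemma \ref{lem:prism}(i), this preserves the cells and raises $\psi(X)$ by $k\delta\sqrt t$. The images for different $k$ are therefore disjoint, and each has Gaussian measure at least $e^{-R-1/2}\gamma(E)$. Thus $\gamma(E)\le\delta e^{R+1/2}$. Altogether,
\[
\limsup\EE[\one_A\beta]\le\eps Be^{R+1/2}+\limsup\Prb(A\cap\{D>R\})\,.
\]
Let $\eps\to0$ and then $R\to\infty$.

\textit{Step 2. Comparison along lines.} Let $\widetilde C=\{g-r\nu:g\in C_B,\ r\ge0\}$. By convexity of $C$, the points with $r\le B$ belong to $C$, and all the others satisfy $\ip{g-r\nu}\nu<D-B$. Hence
\[
\gamma(C\triangle\widetilde C)\le\beta+\Phi(D-B)\,.
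\]
A line parallel to $\nu$ either misses $\widetilde C$ or meets it in a half-line $\{\ip g\nu\le d\}$ with $d\le D$. On such a half-line the Gaussian mean of $\ip g\nu$ is $-\varrho(d)\le-\varrho(D)$. So the integral of $\ip g\nu+\varrho(D)$ over $\widetilde C$ with respect to $\gamma$ is nonpositive. By Cauchy--Schwarz,
\[
\gamma(C)\big(\varrho(D)-W_t\big)=\int_C\big(\ip g\nu+\varrho(D)\big)\,d\gamma(g)\le\big(1+\varrho(D)\big)\sqrt{\beta+\Phi(D-B)}\,.
\]

\textit{Step 3. Conclusion.} We use Step 2 on the event $\{|D|\le R,\ \gamma(C)>\eta\}$, where $\varrho(D)\le1+R$. Off this event we use $\varrho(D)-W_t\le1+|D|$. With a constant $C'$ depending only on $L$ and $T$, this gives
\[
\EE\big[\one_A(\varrho(D)-W_t)_+\big]\le\frac{2+R}\eta\sqrt{\EE[\one_A\beta]+\Phi(R-B)}+C'\sqrt{R^{-2}+\eta}\,.
\]
Let $c\to\infty$, then $B\to\infty$, and finally $R\to\infty$ and $\eta\to0$.
\end{proof}

\section{The Radial Profile for Theorem \ref{thm:ball}}

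\begin{Prop}\label{prop:radial}
Let $K^n\subset\RR^n$, $n\to\infty$, be polyhedra satisfying \eqref{eq:range} with $\gamma(K^n)$ bounded away from zero. Along a subsequence, the measures $\mu_0^n,\mu_1^n,\mu_2^n$ converge weakly, and their limits satisfy \eqref{eq:profile} for a nonincreasing $U\colon\RR\to[0,1]$.
\end{Prop}

\begin{proof}
Write $K=K^n$ and $U_n(z)=\Prb\{X\in K\mid\xi(X)=z\}$, with $U_n=1$ to the left of the range of $\xi$. This function is nonincreasing because $K$ is convex and contains the origin. By Helly's theorem we may assume that $U_n\to U$ at all continuity points of a nonincreasing $U$.

\textit{Step 1. The measure $\mu_2$.} Under radial projection of $\partial K$ to the unit sphere, $h\,d\cH^{n-1}$ becomes $|x|^n$ times surface measure. With $q_n$ the density of $\xi(X)$, this gives
\[
\mu_2^n(dz)=\sqrt2\,\big(1+z\sqrt{2/n}\big)\,q_n(z)\,\big(-dU_n(z)\big)\,.
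\]
The product $(1+z\sqrt{2/n})\,q_n(z)$ is the density of $(\chi^2_{n+2}-n)/\sqrt{2n}$. Like $q_n$, it converges uniformly to $\varphi$ by the local limit theorem. Hence $\mu_2^n$ is bounded and tight, and it converges weakly to $\sqrt2\,\varphi\cdot(-dU)$. By \eqref{eq:range}, $\mu_0^n$ and $\mu_1^n$ are bounded and tight as well, so they converge along a further subsequence.

\textit{Step 2. A conditional entropy bound.} Fix $t\in(0,1)$ and write $Y=Y_t$. With $F_i$ the $i$-th facet of $K$ and $p_t$ the density of $\sqrt t\,G$, let
\[
S_i^Y=\int_{F_i}p_t(x-Y)\,d\cH^{n-1}(x),\qquad m(Y)=\sum_i\frac{S_i^Y}{c_i},\qquad f(Y)=\Prb\{X\in K\mid Y\}\,.
\]
We claim that
\begin{equation}\label{eq:conditional}
\EE\big(m(Y)-\cE(f(Y))\big)_+\to0\,.
\end{equation}
In the coordinates $(x-Y)/\sqrt t$, the $i$-th facet has signed distance $d_i=(c_i-\ip Y{u_i})/\sqrt t$ from the origin and Gaussian area $\sqrt t\,S_i^Y$. Call $i$ \emph{typical} if $|d_i-\sqrt t\,c_i|\le n^{-1/8}\sqrt t\,c_i$. Let $K^Y\supset K$ be the intersection of the typical half-spaces. Theorem \ref{thm:main}, applied in these coordinates with $L=3/\eps^2$, gives uniformly in $Y$
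\begin{equation}\label{eq:typical}
\sum_{i\ {\rm typical}}\frac{S_i^Y}{c_i}\le\cE\big(\Prb\{X\in K^Y\mid Y\}\big)+o(1)\,.
\end{equation}
By \eqref{eq:bridge}, given $X=x\in V_i$, the law of $d_i$ is $\cN\big(\sqrt t\,c_i-(1-t)\psi(x)/\sqrt t,\;1-t\big)$. So $i$ is typical with probability $1-o(1)$, uniformly in $i$ and in $x\in V_i$ with $\psi(x)$ bounded. This has two consequences.

First, taking $x\in F_i$, the expectation of the terms of $m(Y)$ missing in \eqref{eq:typical} is $o(1)\sum_iS_i/c_i=o(1)$.

Second, if $X\in K^Y\setminus K$, then $\psi(X)>0$ and the index $i$ with $X\in V_i$ is not typical. The variables $\psi(X)_+$ are tight, since $\var\psi(X)\le1$ and $\gamma(K)$ is bounded away from zero. Hence $\Prb\{X\in K^Y\setminus K\}\to0$. By uniform continuity of $\cE$, we may then replace $K^Y$ by $K$ in \eqref{eq:typical}, up to an error tending to zero in mean. This proves \eqref{eq:conditional}.

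\textit{Step 3. The measure $\mu_0$.} Let $\zeta=\xi(Y/\sqrt{1-t})$, which has density $q_n$. By \eqref{eq:bridge},
\begin{equation}\label{eq:zeta}
\zeta-\xi(X)=-t\,\xi(X)+t\,\xi(G^*)+\sqrt{2t(1-t)/n}\;\ip X{G^*}\,.
\end{equation}
Let $w\ge0$ be Lipschitz with compact support. By \eqref{eq:zeta}, $w(\xi(x))\le\EE[w(\zeta)\mid X=x]+C_w\sqrt t$ for all $x$, with $C_w$ depending only on $w$. Integrate this over $\partial K$ against $h^{-1}\gamma\,d\cH^{n-1}$, which has mass at most $2$ for large $n$. Using \eqref{eq:conditional} and then the concavity of $\cE$, we get
\[
\int w\,d\mu_0^n\le\EE[w(\zeta)m(Y)]+2C_w\sqrt t\le\EE\Big[w(\zeta)\,\cE\big(\Prb\{X\in K\mid\zeta\}\big)\Big]+2C_w\sqrt t+o(1)\,.
\]
By rotation invariance, $X/|X|$ is independent of $(|X|,|Y|)$, so $\Prb\{X\in K\mid\zeta\}=\EE[U_n(\xi(X))\mid\zeta]$. Since $U_n$ is monotone with values in $[0,1]$,
\[
\EE\big|U_n(\xi(X))-U_n(\zeta)\big|\le\Prb\{|\zeta-\xi(X)|>t^{1/4}\}+\sup_z\Prb\{|\zeta-z|\le t^{1/4}\}\le Ct^{1/4}
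\]
for large $n$, by \eqref{eq:zeta} and the boundedness of $q_n$. We may thus replace $\Prb\{X\in K\mid\zeta\}$ by $U_n(\zeta)$, with an error that tends to zero with $t$, uniformly in large $n$. Finally, $\EE[w(\zeta)\cE(U_n(\zeta))]\to\int w\,\varphi\,\cE(U)\,dz$ by dominated convergence. Letting $n\to\infty$ and then $t\to0$ shows that $\mu_0\le\varphi\,\cE(U)\,dz$.
\end{proof}

\end{document}
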